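\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,cite}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\dd}{\,d}
\newcommand{\dbar}{\overline\partial}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\title[Spectral sets inside the numerical range]{Spectral Sets inside the Numerical Range and the Decay of Hilbert Space Semigroups}
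\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complete Crouzeix inequality holds, with a universal constant, on a subset of the numerical range that is in general neither convex nor connected. One may remove from the numerical range of $A$, simultaneously, every disk with center $a$ and radius $\|(aI-A)^{-1}\|^{-1}$ whose radius is at least $\lambda$ times the depth of its center. This is true for every $\lambda>1$ and false for every $\lambda<1$. We deduce a Crouzeix inequality in hyperbolic geometry. We also show that the Gearhart--Pr\"uss resolvent condition for a contraction semigroup yields a Lyapunov norm with the exact exponential rate and with distortion bounded by an absolute constant. Finally, for arbitrary growth of the resolvent along the imaginary axis, the smooth orbits of every bounded Hilbert space semigroup obey the decay law of normal semigroups.
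\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $A$ be a bounded operator on a complex Hilbert space $H$, and let $K_A$ be the closure of its numerical range $W(A)=\{\ip{Ax}{x}:\norm x=1\}$. Following work of Delyon and Delyon \cite{DD}, Crouzeix \cite{Cr07} proved in 2007 that
\begin{equation}\label{eq:crouzeix}
        \norm{F(A)}\leq\kappa_0\max_{z\in K_A}\norm{F(z)}
\end{equation}
for all matrix-valued polynomials $F$, with $\kappa_0=11.08$. His conjecture \cite{Cr04,Cr07} was that $\kappa_0=2$ suffices. Crouzeix and Palencia \cite{CP} reached $1+\sqrt2$. In 2026 the constant $2$ was obtained for scalar polynomials by Jin \cite{Jin} and by Lorist and Schwenninger \cite{LS}. For matrix-valued polynomials it was obtained in dimension three by \AA hag, Czy\.z, and Virtanen \cite{ACV}, and then in general in two preprints of OpenAI \cite{OAI1,OAI2}.

The constant in \eqref{eq:crouzeix} is thus settled, and this paper is about the set. The numerical range is often too large to be informative. For example, if $W(A)$ lies in the right half-plane and touches the imaginary axis, then \eqref{eq:crouzeix} gives no decay of $e^{-tA}$, although the decay may be exponential. The missing information is usually supplied by the resolvent. Put
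\[
        r_A(a)=\norm{(aI-A)^{-1}}^{-1},
\]
with $r_A=0$ on the spectrum $\sigma(A)$. We call an open disk $D(a,r)$ \emph{admissible} for $A$ if $r\leq r_A(a)$. Admissible disks miss the spectrum, and it is natural to ask which of them can be cut out of the numerical range.

Recall that a compact set $X\supset\sigma(A)$ is a \emph{complete $C$-spectral set} for $A$ if $\norm{F(A)}\leq C\max_X\norm F$ for all matrix-valued rational functions with poles off $X$. It is a \emph{$C$-spectral set} if this holds for scalar functions. Crouzeix and Greenbaum \cite{CG19,CG26} and Greenbaum and Wellen \cite{GW} showed that finitely many admissible disks can be removed from $K_A$. Their general bounds grow linearly with the number of disks. Badea, Beckermann, and Crouzeix \cite{BBC} treated finite intersections of disks of the Riemann sphere. Dritschel, Est\'evez, and Yakubovich \cite{DEY} treated nonconvex domains satisfying an exterior disk condition, with constants depending on the domain. Most recently, Putinar and Tsikalas \cite{PT} obtained the complete bound $2$ for two disks, together with bounds for nonconvex analytic domains in terms of their geometry.

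Our main result allows infinitely many disks, of all sizes, at a cost that does not depend on their configuration. For $\lambda>0$, define
\begin{equation}\label{eq:X}
 X_\lambda(A)=K_A\setminus\bigcup\bigl\{D(a,r_A(a)):a\in\C,\ r_A(a)\geq\lambda\dist(a,\C\setminus K_A)\bigr\}.
\end{equation}
All centers on or outside $\partial K_A$ occur in this union. In particular, $X_\lambda(A)$ meets $\partial K_A$ only at points of the spectrum.

\begin{theorem}\label{thm:main}
For every $\lambda>1$ there is a constant $C_\lambda$, depending only on $\lambda$, such that $X_\lambda(A)$ is a complete $C_\lambda$-spectral set for every bounded Hilbert space operator $A$.
\end{theorem}

Each point of $X_\lambda(A)$, viewed as a $1\times1$ matrix, has numerical range in $K_A$ and satisfies all the resolvent bounds used in \eqref{eq:X}. Hence no smaller set can be derived from these data. The theorem says that normal operators are the worst case, up to the factor $C_\lambda$.

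The condition $\lambda>1$ forces the removed disks to cross the boundary of the numerical range. This is the correct threshold.

\begin{theorem}\label{thm:threshold}
For every $0<\lambda<1$ there is a contraction $T$ such that $X_\lambda(T)$ is not a $C$-spectral set for $T$ for any $C$.
\end{theorem}

A first consequence of Theorem~\ref{thm:main} is a Crouzeix inequality in hyperbolic geometry. For a contraction $T$, put
\[
 V(T)=\left\{\frac{2\ip{Tx}{x}}{\norm x^2+\norm{Tx}^2}:x\neq0\right\},\qquad
 W_{\mathrm{hyp}}(T)=\left\{z\in\overline\D:\frac{2z}{1+\abs z^2}\in\overline{V(T)}\right\}.
\]
The set $V(T)$ is convex, and $z\mapsto2z/(1+\abs z^2)$ carries the Poincar\'e disk to the Klein disk. Thus $W_{\mathrm{hyp}}(T)$ is hyperbolically convex. It is a form of the conformal range \cite{Lakos}, or scaled relative graph \cite{Pates}.

\begin{corollary}\label{cor:hyperbolic}
There is an absolute constant $C$ such that $W_{\mathrm{hyp}}(T)$ is a complete $C$-spectral set for every contraction $T$.
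\end{corollary}

We turn to semigroups, where $A$ may be unbounded. Suppose that $-A$ generates a contraction semigroup and that $r_A(i\xi)\geq r>0$ for all real $\xi$. The theorem of Gearhart and Pr\"uss \cite{Gearhart,Pruss} gives exponential decay, and Wei \cite{Wei} proved the bound $\norm{e^{-tA}}\leq e^{\pi/2}e^{-rt}$; see also \cite{HS}. We show that a bound of this form always comes from a Lyapunov norm.

\begin{theorem}\label{thm:lyapunov}
There is an absolute constant $C$ with the following property. If $-A$ generates a contraction $C_0$-semigroup on $H$ and $r_A(i\xi)\geq r>0$ for all $\xi\in\R$, then $H$ has a Hilbert norm $\norm{\cdot}_*$ such that
\[
 \norm x\leq\norm x_*\leq C\norm x,\qquad
 \norm{e^{-tA}x}_*\leq e^{-rt}\norm x_*\qquad(x\in H,\ t\geq0).
\]
\end{theorem}

When the resolvent is unbounded on the imaginary axis, only smooth orbits can decay at a uniform rate. Batty and Duyckaerts \cite{BD} estimated this rate on Banach spaces, with a logarithmic loss. On Hilbert spaces, Borichev and Tomilov \cite{BT} found the optimal rate for polynomial resolvent growth. This was extended by Batty, Chill, and Tomilov \cite{BCT}, and then by Rozendaal, Seifert, and Stahn \cite{RSS} to all growth functions of positive increase. The last paper also contains estimates for slower growth. The next theorem needs no condition on the growth.

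\begin{theorem}\label{thm:decay}
Let $-A$ generate a $C_0$-semigroup on $H$ with $\norm{e^{-tA}}\leq L$ for $t\geq0$, and put $r(\xi)=\min\{1,r_A(i\xi)\}$. Then, with an absolute constant $C$,
\begin{equation}\label{eq:decay}
 \norm{e^{-tA}(I+A)^{-1}}\leq CL^4\sup_{\xi\in\R}\frac{e^{-tr(\xi)}}{1+\abs\xi}\qquad(t\geq0).
\end{equation}
\end{theorem}

This estimate is sharp for normal generators. Indeed, if $A$ is normal and $r(\xi)<1$, then $\sigma(A)$ contains a point at distance $r(\xi)$ from $i\xi$. The supremum in \eqref{eq:decay} is therefore at most $\max\{e^{-t},2\norm{e^{-tA}(I+A)^{-1}}\}$. If the spectrum misses the imaginary axis and $r(\xi)\geq c\abs\xi^{-\alpha}$ for large $\abs\xi$, then \eqref{eq:decay} gives the rate $t^{-1/\alpha}$ of \cite{BT}. With $r(\xi)\geq1/\log\abs\xi$ instead, it gives $O(e^{-2\sqrt t})$.

We do not determine the best constants. Proposition~\ref{prop:lower} shows that $C_\lambda\geq e^{\pi/2}$ for every $\lambda>1$, so the constant $2$ does not survive the passage to $X_\lambda(A)$. The endpoint $\lambda=1$ is also left undecided.

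To prove Theorem~\ref{thm:main}, we write
\begin{equation}\label{eq:idea}
        F=F_0+\sum_nk_n^2F_n.
\end{equation}
Here $F_0$ and the scalar functions $k_n$ are holomorphic near the whole numerical range, and $\sum_n\abs{k_n}$ is bounded. The singularities of each $F_n$ lie in a cluster of admissible disks of a single size. The double-layer method of \cite{CP,CG19} bounds each $F_n(A)$. These bounds do not accumulate, because the sum in \eqref{eq:idea} is the product of a row, a diagonal matrix, and a column, and the row and column are controlled by the numerical range, as in \cite{ACV}. The decomposition combines Vitushkin's localization \cite{Vitushkin} with Jones's interpolating functions \cite{Jones}. Convexity supplies the packing condition that these functions require. Unconditional decompositions of a similar kind were used on sectors by Franks and McIntosh \cite{FM}, and separation of singularities was applied to spectral sets in \cite{DEY}. We use \eqref{eq:crouzeix} only with some absolute constant $\kappa_0$.

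Section~\ref{sec:local} contains the estimate for one cluster of disks. The functions $k_n$ are constructed in Section~\ref{sec:geometry}, and Theorem~\ref{thm:main} and Corollary~\ref{cor:hyperbolic} are proved in Section~\ref{sec:main}. Section~\ref{sec:counterexample} gives the example for Theorem~\ref{thm:threshold}. Sections~\ref{sec:accretive} and~\ref{sec:decay} prove Theorems~\ref{thm:lyapunov} and~\ref{thm:decay}.

\section{Clusters of admissible disks}\label{sec:local}

We use two standard facts about admissible disks. First, $r_A$ is $1$-Lipschitz, so a disk contained in an admissible disk is admissible. Second, let $\psi$ be a M\"obius map from $\widehat\C\setminus D$ onto $\overline\D$. Then $D$ is admissible if and only if the pole of $\psi$ is off $\sigma(A)$ and $\norm{\psi(A)}\leq1$. This holds by definition for one choice of $\psi$. It follows for the others because automorphisms of $\D$ send contractions to contractions.

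Functions holomorphic near $\sigma(A)$ are applied to $A$ by the Riesz--Dunford calculus, entry by entry. The letter $C$ denotes an absolute constant, which may change from line to line.

The next lemma follows the method of \cite{CP,CG19}. Its last step is a variant of the argument of Ransford and Schwenninger \cite{RS}.

\begin{lemma}\label{lem:local}
Let $E$ be a compact set covered by admissible disks of radius $\rho$, all contained in one disk of radius $3\rho$. If $g$ is a matrix-valued holomorphic function on $\C\setminus E$ with $\norm g\leq1$, then $\norm{g(A)}\leq20$.
\end{lemma}

\begin{proof}
Take a finite subcover with distinct centers $a_j$. Choose $s<\rho$, as close to $\rho$ as we wish, so that the disks $D(a_j,s)$ still cover $E$, no two of their boundary circles are tangent, and no three have a common point. Let $Y$ be the complement in $\widehat\C$ of the union of the closed disks. Then $\sigma(A)\subset Y$, and $\partial Y$ consists of finitely many piecewise circular Jordan curves.

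If $\zeta\in\partial Y$ lies on the $j$th circle, then $a_j$ is a nearest center to every point of the segment $[a_j,\zeta]$. The sectors subtended by the arcs of $\partial Y$ therefore have disjoint interiors. Their total area is at most $9\pi\rho^2$, so
\[
        m:=\frac{\operatorname{length}(\partial Y)}{2\pi s}\leq\frac{9\rho^2}{s^2}.
\]

On the $j$th circle, the outward normal of $Y$ is $\nu=(a_j-\zeta)/s$. We have
\[
 \nu(\zeta I-A)^{-1}=s^{-1}U(I-U)^{-1},\qquad U=(\zeta-a_j)(A-a_jI)^{-1},\qquad\norm U<1.
\]
Since $\Ree\,U(I-U)^{-1}\succeq-I/2$, the double-layer density
\[
        \mu(\zeta,A)=\frac1\pi\Ree\bigl(\nu(\zeta I-A)^{-1}\bigr)
\]
satisfies $\mu(\zeta,A)+I/(2\pi s)\succeq0$. For bounded holomorphic $h$ on $Y$, the Cauchy formula with nontangential boundary values reads
\begin{equation}\label{eq:cauchy}
 h(A)=h(\infty)\otimes I+\frac1{2\pi}\int_{\partial Y}h(\zeta)\otimes\nu(\zeta I-A)^{-1}\abs{d\zeta}.
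\end{equation}
Taking $h=1$ shows that $\mu(\cdot,A)$ has integral zero. Thus $\mu(\cdot,A)$ is the difference of two positive densities, each of mass $mI$.

Suppose that $h$ is matrix-valued with $\norm h\leq1$ on $Y$, and define
\[
 \widetilde h(z)=\frac1{2\pi}\int_{\partial Y}h(\zeta)^*\frac{\nu}{\zeta-z}\abs{d\zeta}\qquad(z\in Y).
\]
By \eqref{eq:cauchy},
\[
 S:=h(A)+\widetilde h(A)^*=h(\infty)\otimes I+\int_{\partial Y}h(\zeta)\otimes\mu(\zeta,A)\abs{d\zeta},
\]
so $\norm S\leq1+2m$. The same calculation applies with a point of $Y$ in place of $A$, and gives $\|\widetilde h\|\leq2+2m$ on $Y$.

Let $\kappa$ be the supremum of $\norm{h(A)}$ over all such $h$, of all sizes. It is finite by \eqref{eq:cauchy}. With $R=h(A)$, one has
\[
        RR^*R=RS^*R-(h\widetilde hh)(A).
\]
Hence $\kappa^3\leq(1+2m)\kappa^2+(2+2m)\kappa$, that is, $\kappa\leq2+2m$. Apply this to $h=g|_Y$ and let $s\to\rho$.
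\end{proof}

\section{Exterior cones and interpolating functions}\label{sec:geometry}

In this section $G$ is a bounded convex domain, $d(z)=\dist(z,\C\setminus G)$, and $\lambda>1$. We fix finitely many disks $D_j=D(a_j,r_j)$ with $r_j\geq\lambda d(a_j)$, and put
\begin{equation}\label{eq:setting}
        \Omega=G\setminus\bigcup_j\overline{D_j},\qquad\Sigma=G\cap\partial\Omega.
\end{equation}
Every point of $\Sigma$ lies in some $\overline{D_j}$.

\begin{lemma}\label{lem:graphs}
The set $\Sigma$ is contained in a finite union of rotated Lipschitz graphs. The number of graphs and their Lipschitz constants are bounded in terms of $\lambda$ alone.
\end{lemma}

\begin{proof}
Let $z\in\Sigma\cap\overline{D_j}$. Choose $p\notin G$ with $\abs{p-a_j}\leq r_j/\lambda$. By convexity, some closed half-plane with $p$ on its boundary misses $G$. Hence $D_j\setminus G$ contains an open disk $\Delta$ of radius $(1-\lambda^{-1})r_j/2$. The open rays from $z$ through the points of $\Delta$ form an infinite open cone $\mathcal C_z$. Its half-angle is at least $2\beta$, where $\sin2\beta=(1-\lambda^{-1})/4$.

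Let $y\in\mathcal C_z\cap G$ lie on the ray through $w\in\Delta$. The segment $[z,y]$ is contained in $G$, so it does not contain $w$. Therefore $y\in[z,w]\subset\overline{D_j}$. This shows that $\mathcal C_z$ misses $\Omega$. Since $\mathcal C_z$ is open, it also misses $\Sigma$.

Take $\lceil2\pi/\beta\rceil$ equally spaced directions. Assign to each $z\in\Sigma$ one of them that is within angle $\beta$ of the axis of $\mathcal C_z$. If distinct points $z,z'$ receive the same direction $e$, then both $z-z'$ and $z'-z$ make an angle of at least $\beta$ with $e$. These points therefore lie on the graph of a function over $e^\perp$ with Lipschitz constant $\cot\beta$. Such a function extends to the whole line with the same constant.
\end{proof}

We need the following extension of the Hayman--Wu theorem, due to Bishop and Jones \cite{BJ}. Let $\Gamma$ be a connected set whose length in every disk of radius $r$ is at most $M_0r$. Then every conformal map $\varphi$ from a simply connected domain $G$ onto $\D$ satisfies
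\begin{equation}\label{eq:BJ}
        \int_{\Gamma\cap G}\abs{\varphi'(z)}\abs{dz}\leq C(M_0).
\end{equation}
In particular, this applies to the graphs in Lemma~\ref{lem:graphs}.

Choose a maximal family of points $z_n\in\Sigma$ such that
\[
        \abs{z_n-z_m}\geq10^{-3}\min\{d_n,d_m\}\quad(n\neq m),\qquad d_n=d(z_n).
\]
By maximality, the disks $D(z_n,d_n/1000)$ cover $\Sigma$. Put $B_n=D(z_n,d_n/100)$. Since $d$ is $1$-Lipschitz, two intersecting disks $B_n$ have comparable radii. The separation of the centers then shows that the family $(B_n)$ is locally finite in $G$, with overlap bounded by an absolute constant.

\begin{lemma}\label{lem:jones}
There are holomorphic functions $k_n$ on $G$ and a constant $M_\lambda$, depending only on $\lambda$, such that
\[
        \abs{k_n}\geq\tfrac12\ \text{ on }B_n,\qquad
        \sum_n\abs{k_n}^2\leq M_\lambda\ \text{ on }G.
\]
\end{lemma}

\begin{proof}
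Let $\varphi:G\to\D$ be conformal. By the Koebe theorems, $1-\abs{\varphi(z_n)}^2\leq Cd_n\abs{\varphi'(z)}$ for $z\in B_n$. One of the graphs in Lemma~\ref{lem:graphs} passes through $z_n$, and it has length at least $d_n/100$ in $B_n$. Bounded overlap and \eqref{eq:BJ} give
\[
        \sum_n\bigl(1-\abs{\varphi(z_n)}^2\bigr)\leq M,
\]
where $M$ depends only on $\lambda$. Fix $\varphi$ and put $w_n=\varphi(z_n)$, numbered so that $\abs{w_n}$ is nondecreasing. Applying the last bound after composition with an automorphism of $\D$, we get
\begin{equation}\label{eq:carleson}
 \sum_m\frac{(1-\abs{w_m}^2)(1-\abs w^2)}{\abs{1-\overline{w_m}w}^2}\leq M\qquad(w\in\D).
\end{equation}

We now use the formula of Jones \cite{Jones}. With $w=\varphi(z)$, set
\[
 V_n(w)=\sum_{m\geq n}(1-\abs{w_m}^2)\frac{1+\overline{w_m}w}{1-\overline{w_m}w},\qquad
 k_n(z)=\left(\frac{1-\abs{w_n}^2}{1-\overline{w_n}w}\right)^2\exp\frac{V_n(w_n)-V_n(w)}M.
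\]
Put $t_m=(1-\abs{w_m}^2)^2/\abs{1-\overline{w_m}w}^2\leq4$. Then $\Ree V_n(w)\geq\sum_{m\geq n}t_m$. For $m\geq n$ one has $1-\abs{w_mw_n}^2\leq2(1-\abs{w_n}^2)$, so \eqref{eq:carleson} gives $\Ree V_n(w_n)\leq2M$. Consequently,
\[
 \abs{k_n(z)}\leq e^2t_n\exp\Bigl(-\frac1M\sum_{m\geq n}t_m\Bigr)\leq30,\qquad
 \sum_n\abs{k_n(z)}\leq e^2\int_0^\infty e^{-t/M}\dd t=e^2M.
\]
We may take $M_\lambda=30e^2M$. Finally, $k_n(z_n)=1$, and the Schwarz lemma on $D(z_n,d_n)$ gives $\abs{k_n-1}\leq31/100$ on $B_n$.
\end{proof}

\section{Localization and the complete bound}\label{sec:main}

\begin{proposition}\label{prop:decomposition}
In the setting of Section~\ref{sec:geometry}, let $F$ be a matrix-valued holomorphic function on $\Omega$ with $\norm F\leq1$. Then
\begin{equation}\label{eq:decomposition}
        F=F_0+\sum_{n\geq1}k_n^2F_n\qquad\text{on }\Omega,
\end{equation}
where $F_0$ is holomorphic on $G$ with $\norm{F_0}\leq1+CM_\lambda$, and $F_n$ is holomorphic on $\C\setminus(\Sigma\cap\overline{B_n})$ with $\norm{F_n}\leq C$.
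\end{proposition}

\begin{proof}
Extend $F$ by zero to $G$. The extension is bounded, and it is holomorphic on $G\setminus\Sigma$.

Take smooth functions $0\leq\eta_n\leq1$ with compact support in $B_n$, equal to one on $D(z_n,d_n/1000)$, and satisfying $\abs{\nabla\eta_n}\leq C/d_n$. Put $\chi_n=\eta_n\prod_{m<n}(1-\eta_m)$. Then $\sum_n\chi_n=1$ on a neighborhood of $\Sigma$. Bounded overlap gives $\abs{\nabla\chi_n}\leq C/d_n$. Define
\[
 F_n(z)=\frac{\chi_n(z)F(z)}{k_n(z)^2}
 -\frac1\pi\int_{B_n}\frac{F(\zeta)\,\dbar\chi_n(\zeta)}{k_n(\zeta)^2(z-\zeta)}\dd m_2(\zeta),
\]
where $m_2$ is area measure and the first term is zero outside $B_n$. Since $\abs{k_n}\geq1/2$ on $B_n$, we have $\norm{F_n}\leq C$. In the sense of distributions,
\[
        \dbar F_n=\chi_nk_n^{-2}\,\dbar F.
\]
The right side is supported in $\Sigma\cap\supp\chi_n$, and $F_n$ is continuous off this set. Hence $F_n$ is holomorphic there.

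By Lemma~\ref{lem:jones}, the series $\sum_nk_n^2F_n$ converges pointwise on $G$, with partial sums bounded by $CM_\lambda$. It can therefore be differentiated term by term as a distribution, and
\[
        \dbar\Bigl(F-\sum_nk_n^2F_n\Bigr)=\Bigl(1-\sum_n\chi_n\Bigr)\dbar F=0.
\]
By Weyl's lemma, the function in parentheses on the left agrees almost everywhere with a holomorphic function $F_0$ on $G$. Both sides of \eqref{eq:decomposition} are holomorphic on $\Omega$, so they agree everywhere on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F$ be rational with $\norm F<1$ on $X_\lambda(A)$. Let $U$ be the open set of points that are not poles and at which $\norm F<1$. The compact set $K_A\setminus U$ is covered by finitely many of the disks $D_j^0=D(a_j,r_A(a_j))$ in \eqref{eq:X}.

Put $\lambda'=(1+\lambda)/2$. Choose $r_j<r_A(a_j)$ so that the disks $D_j=D(a_j,r_j)$ still cover $K_A\setminus U$, and $r_j>\lambda'\dist(a_j,\C\setminus K_A)$. Let $G$ be the open $\varepsilon$-neighborhood of $K_A$. For small $\varepsilon$,
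\[
        G\subset U\cup\bigcup_jD_j,\qquad r_j\geq\lambda'\dist(a_j,\C\setminus G).
\]
We are now in the setting \eqref{eq:setting}, with parameter $\lambda'$, and $\sigma(A)\subset\Omega\subset U$. Proposition~\ref{prop:decomposition} and bounded convergence give
\begin{equation}\label{eq:operator-decomposition}
 F(A)=F_0(A)+\sum_n(I\otimes k_n(A))\,F_n(A)\,(I\otimes k_n(A)).
\end{equation}

Fix $n\geq1$ and put $\rho=d_n/4$. Let $z\in\Sigma\cap\overline{B_n}$, and choose $j$ with $z\in\overline{D_j}$. Then $d(z)\leq d(a_j)+r_j\leq2r_j$, so $r_j\geq\rho$. Since $z\in D_j^0$, some open disk of radius $\rho$ contains $z$ and lies in $D_j^0$. This disk is admissible, and it is contained in $D(z_n,3\rho)$. Lemma~\ref{lem:local} therefore gives $\norm{F_n(A)}\leq C$.

By Runge's theorem, \eqref{eq:crouzeix} holds for matrix-valued functions holomorphic on $G$. Thus $\norm{F_0(A)}\leq\kappa_0(1+CM_{\lambda'})$. For the same reason, each finite row and each finite column formed by the operators $k_n(A)$ has norm at most $\kappa_0M_{\lambda'}^{1/2}$. A partial sum of the series in \eqref{eq:operator-decomposition} is the product of such a row, the diagonal matrix with entries $F_n(A)$, and such a column. We conclude that
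\[
        \norm{F(A)}\leq\kappa_0(1+CM_{\lambda'})+C\kappa_0^2M_{\lambda'}.
\]
This bound depends only on $\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyperbolic}]
It is enough to show that $X_2(T)\subset W_{\mathrm{hyp}}(T)$. The set $V(T)$ is the numerical range of $2(I+T^*T)^{-1/2}T(I+T^*T)^{-1/2}$, so it is a convex subset of $\overline\D$. Let $z\in\overline\D\setminus W_{\mathrm{hyp}}(T)$. After a rotation, there is $s\in(-1,1)$ such that
\[
        s(I+T^*T)-2\Ree T\succeq0,\qquad s(1+\abs z^2)-2\Ree z<0.
\]
If $s>0$, put $\varepsilon=s$. Otherwise let $\varepsilon>0$ be small. In either case $a=(1+(\varepsilon-s)z)/\varepsilon$ satisfies $\abs a>1$, so $a\notin K_T$. Define the real number $b$ by the identity
\[
 s(1+\abs w^2)-2\Ree w+(\varepsilon-s)\abs{w-z}^2=\varepsilon\bigl(\abs{w-a}^2-b\bigr)\qquad(w\in\C).
\]
Taking $w=z$ gives $\abs{z-a}^2<b$. Substituting $T$ for $w$, with adjoints on the left, gives $(T-aI)^*(T-aI)\succeq bI$. Hence $z$ lies in the admissible disk $D(a,\sqrt b)$, whose center is outside $K_T$. Thus $z\notin X_2(T)$.
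\end{proof}

\section{Disks that do not reach the boundary}\label{sec:counterexample}

The example is built in the functional model of Sz.-Nagy and Foias \cite{SNF}. It rests on the unboundedness of triangular truncation, tested on the Hilbert matrix. A related failure of resolvent tests for contractions was found by Kupin and Treil \cite{KT}.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Choose $0<c<1$ and $\gamma>0$ with $(c^2-\pi\gamma)/(1+\pi\gamma)\geq\lambda$. For a large integer $q$, put
\[
 N_j=q^j,\qquad\theta_j(z)=\frac{z^{N_j}-c}{1-cz^{N_j}}\quad(j\geq1),\qquad
 \rho_n=\exp(-q^{-n-1/2})\quad(n\geq0).
\]
On the circle $\abs z=\rho_n$, the number $\abs{z}^{N_j}$ is either at least $\exp(-q^{-1/2})$ or at most $\exp(-q^{1/2})$. We can therefore fix $q$ so that $\abs{\theta_j}\geq c^2$ on all these circles, for all $j$, and so that the zeros of $\theta_j$ lie in the annulus $\rho_{j-1}<\abs z<\rho_j$.

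For $m\geq2$, let $\Gamma$ be the matrix of order $2m$ with entries $\Gamma_{ij}=1/(i-j)$ when $i$ is odd and $j$ is even, and zero otherwise. Hilbert's inequality gives $\norm\Gamma\leq\pi$. Put
\[
        \Theta=\Theta_0+\gamma\Gamma,\qquad\Theta_0=\diag(\theta_1,\ldots,\theta_{2m}).
\]
Then
\begin{equation}\label{eq:condition}
        \norm\Theta_\infty\norm{\Theta(a)^{-1}}\leq\lambda^{-1}\qquad(\abs a=\rho_n,\ n\geq0).
\end{equation}
Moreover, $\Theta^{-1}=\Theta_0^{-1}-\gamma\Theta_0^{-1}\Gamma\Theta_0^{-1}$ has only simple poles in $\overline\D$, located at the zeros of the $\theta_j$.

Let $H^2$ be the $\C^{2m}$-valued Hardy space, and let $H^2_-$ be its orthogonal complement in $L^2$ of the unit circle. Write $P_+$ and $P_-$ for the corresponding projections. Define
\[
        H_m=\{v\in H^2_-:\Theta v\in H^2\},\qquad T_mv=P_-(zv).
\]
Since $P_+(zv)$ is constant, $T_m$ is a contraction of $H_m$ into itself. Every $v\in H_m$ has the form $P_-(\Theta^{-1}u)$ with $u\in H^2$. It is therefore a finite sum of terms $e_\mu/(z-\mu)$, where $\mu$ runs through the zeros of the $\theta_j$. The operator $f(T_m)$ multiplies each such term by $f(\mu)$. Put $T=\bigoplus_mT_m$.

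We first show that $X_\lambda(T)$ misses every circle $\abs z=\rho_n$. Let $a$ be on one of them, and put $\varphi_a(z)=(z-a)/(1-\overline az)$. For $v\in H_m$,
\[
        \varphi_av=\varphi_a(T_m)v+h,\qquad h=P_+(\varphi_av).
\]
The function $h$ is orthogonal to $\varphi_aH^2$, so it is a constant vector divided by $1-\overline az$. The function $y=(\Theta(a)^*)^{-1}h$ has the same form, and $P_+(\Theta^*y)=h$. Since $\Theta\varphi_av\in\varphi_aH^2$,
\[
        0=\ip{\varphi_av}{\Theta^*y}=\norm h^2+\ip{\varphi_a(T_m)v}{P_-(\Theta^*y)}.
\]
By \eqref{eq:condition}, $\norm{P_-(\Theta^*y)}^2\leq(\lambda^{-2}-1)\norm h^2$. Hence $\norm h^2\leq(\lambda^{-2}-1)\norm{\varphi_a(T_m)v}^2$, and so $\lambda\norm v\leq\norm{\varphi_a(T_m)v}$.

Each $H_m$ is finite-dimensional, so $\lambda\varphi_a(T)^{-1}$ exists and is a contraction. Thus the disk $\{\abs{\varphi_a}<\lambda\}$ is admissible for $T$. Its Euclidean center $a'$ and radius $r'$ satisfy
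\[
        \frac{r'}{1-\abs{a'}}=\frac{\lambda(1+\abs a)}{1+\lambda^2\abs a}\geq\lambda.
\]
Since $K_T\subset\overline\D$, this disk is removed in \eqref{eq:X}. Therefore $a\notin X_\lambda(T)$.

Let $f_m$ equal one on the annuli $\rho_{i-1}<\abs z<\rho_i$ with $i<2m$ odd, and zero elsewhere. It is holomorphic near $X_\lambda(T)$. By Runge's theorem, it suffices to prove that $\norm{f_m(T_m)}\to\infty$. Define $v=(v_1,\ldots,v_{2m})$ by
\[
 v_j=\frac1{z^{N_j}-c}\quad(j\text{ even}),\qquad
 v_i=-\frac\gamma{\theta_i}\sum_{j\text{ even}}\frac{v_j}{i-j}\quad(i\text{ odd}).
\]
Then $v\in H_m$ and $\norm v\leq(1+\pi\gamma)(1-c^2)^{-1/2}\sqrt m$.

For odd $i$, the $i$th component of $f_m(T_m)v$ is the sum of the principal parts of $v_i$ at the roots of $\mu^{N_i}=c$. The residue of $1/\theta_i$ at such a root is $(1-c^2)/(N_i\mu^{N_i-1})$. Hence the coefficient of $z^{-N_i}$ in this component is
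\begin{equation}\label{eq:coefficient}
 -\gamma(1-c^2)\sum_{j\text{ even}}\frac{b_{ij}}{i-j},\qquad
 b_{ij}=\frac1{N_i}\sum_{\mu^{N_i}=c}\frac1{\mu^{N_j}-c}.
\end{equation}
Put $s=q^{\abs{i-j}}$. If $j>i$, then $\mu^{N_j}=c^s$, and $b_{ij}=-1/(c-c^s)\leq-1$. If $j<i$, then $\mu^{N_j}$ is equidistributed over the $s$th roots of $c$, and $b_{ij}=c^{s-1}/(c-c^s)>0$. Every term of the first sum in \eqref{eq:coefficient} is thus positive. For odd $i\leq m$, the terms with $j>i$ contribute at least $\frac12\log m$. It follows that
\[
        \norm{f_m(T_m)v}\geq\tfrac12\gamma(1-c^2)\sqrt{m/2}\,\log m.
\]
Comparison with $\norm v$ shows that $\norm{f_m(T_m)}\to\infty$.
\end{proof}

\section{Contraction semigroups and Lyapunov norms}\label{sec:accretive}

Let $-A$ generate a contraction $C_0$-semigroup. The analog of \eqref{eq:X} is the compact subset
\[
 X^+(A)=\{\infty\}\cup\Bigl(\{\Ree z\geq0\}\setminus\bigcup\bigl\{D(a,r_A(a)):r_A(a)\geq2\Ree a\bigr\}\Bigr)
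\]
of the Riemann sphere. It contains $\sigma(A)$.

\begin{theorem}\label{thm:accretive}
There is an absolute constant $C$ such that
\begin{equation}\label{eq:accretive}
        \norm{F(A)}\leq C\max_{z\in X^+(A)}\norm{F(z)}
\end{equation}
for every matrix-valued rational function $F$ with poles off $X^+(A)$. The same bound holds when $F$ is the Laplace transform of a function in $L^1(0,\infty)$.
\end{theorem}

\begin{proof}
Suppose that $\norm F<1$ on $X^+(A)$. The points of the closed right half-plane at which $F$ has a pole or $\norm F\geq1$ form a compact subset of $\C$. Cover it by finitely many disks $D_j=D(a_j,r_j)$ from the definition of $X^+(A)$.

For large $s>0$, put $\psi(z)=(s-z)/(s+z)$. Then $T=\psi(A)$ is a contraction. Each $\psi(D_j)$ is a disk $D(a_j',r_j')$, and it is admissible for $T$ by the M\"obius criterion of Section~\ref{sec:local}. As $s\to\infty$, one has $\frac s2(1-\psi(z))\to z$ locally uniformly. Hence
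\[
        \tfrac s2r_j'\longrightarrow r_j,\qquad\tfrac s2(1-|a_j'|)\longrightarrow\Ree a_j.
\]
For large $s$ we therefore have $r_j'\geq\frac32(1-|a_j'|)$ for all $j$. Since $K_T\subset\overline\D$,
\[
        X_{3/2}(T)\subset\overline\D\setminus\bigcup_j\psi(D_j).
\]
Theorem~\ref{thm:main}, applied to $F\circ\psi^{-1}$, gives $\norm{F(A)}\leq C_{3/2}$.

For the last assertion, approximate in $L^1(0,\infty)$ by functions $p(t)e^{-t}$, where $p$ is a polynomial. Their Laplace transforms are rational and converge uniformly on the closed half-plane. The corresponding operators converge in norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lyapunov}]
The disks $D(i\xi,r)$ are admissible, so $X^+(A)\subset\{\Ree z\geq r\}\cup\{\infty\}$. Put $A_0=A-rI$ and $B=(I-A_0)(I+A_0)^{-1}$. By \eqref{eq:accretive}, $\overline\D$ is a complete $C$-spectral set for $B$. Paulsen's theorem \cite{Paulsen} states that $B$ is then a contraction for some Hilbert norm satisfying $\norm x\leq\norm x_*\leq C\norm x$. For this norm, $\Ree\ip{A_0x}{x}_*\geq0$ on the domain of $A$. Thus $e^{-tA_0}$ is a contraction semigroup, as required.
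\end{proof}

\begin{proposition}\label{prop:lower}
The constant $C$ in Theorem~\ref{thm:lyapunov} and all the constants $C_\lambda$ in Theorem~\ref{thm:main} are at least $e^{\pi/2}$.
\end{proposition}

\begin{proof}
The preceding proof needs only disks centered on the imaginary axis. Their images under $\psi$ are orthogonal to the unit circle, so the centers of these images lie outside $\overline\D$. Hence Theorem~\ref{thm:lyapunov} holds with $C=C_\lambda$ for each $\lambda>1$.

Now take the standard example $Au=u'$ on $L^2(0,\pi/2)$, with $u(0)=0$. The operator $A-i\xi I$ is unitarily equivalent to $A$, and $A^{-1}$ is the Volterra operator, which has norm one on this interval. Thus the hypothesis holds with $r=1$. On the other hand, $e^{-tA}$ is a truncated translation and has norm one for $t<\pi/2$. It follows that $Ce^{-\pi/2}\geq1$.
\end{proof}

\section{Decay rates for bounded semigroups}\label{sec:decay}

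A bounded semigroup need not be similar to a contraction semigroup. We therefore split the operator into frequency windows of fixed length. In each window we pass to a weaker norm, chosen for that window, in which Theorem~\ref{thm:accretive} applies.

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Write $S(s)=e^{-sA}$. Fix $t$, and let $\delta$ be the supremum in \eqref{eq:decay}. Since $\delta\geq e^{-t}$ and $\norm{S(t)(I+A)^{-1}}\leq L$, we may assume that $t\geq16$. Put $\ell(\xi)=-\log(\delta(1+\abs\xi))$. By the definition of $\delta$,
\begin{equation}\label{eq:ell}
        \ell(\xi)\leq tr(\xi)\leq t.
\end{equation}

For $n\in\Z$, let
\[
        q_n(z)=\int_0^{2/3}e^{2\pi ins}e^{-sz}\dd s.
\]
Bessel's inequality on $[0,1]$ gives
\begin{equation}\label{eq:bessel}
 \sum_n\norm{q_n(A)x}^2\leq L^2\norm x^2,\qquad\sum_n\norm{q_n(A)^*x}^2\leq L^2\norm x^2.
\end{equation}
Let $b$ be the threefold convolution of the indicator function of $[0,2/3]$. It is continuous, it is supported in $[0,2]$, and $b(1)=1/3$. The numbers $\ip{q_n(A)^3x}{y}$ are the Fourier coefficients of the $1$-periodization of $b(s)\ip{S(s)x}{y}$. They are absolutely summable by \eqref{eq:bessel}. Evaluating the Fourier series at zero gives $S(1)=3\sum_nq_n(A)^3$ in the weak operator topology. A second use of \eqref{eq:bessel} yields
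\begin{equation}\label{eq:windows}
 \norm{S(t)(I+A)^{-1}}\leq3L^2\sup_n\norm{q_n(A)S(t-1)(I+A)^{-1}}.
\end{equation}

Fix $n$, and put
\[
 \Lambda=\max\{16,\ell(2\pi n)\},\qquad\omega=\frac\Lambda{8t},\qquad\tau=\frac1\omega,\qquad t'=t-1-\tau.
\]
By \eqref{eq:ell}, $\Lambda\leq t$. Hence $\omega\leq1/8$, $\tau\leq t/2$, and $t'>0$. The operator on the right of \eqref{eq:windows} is $S(\tau)g(A)$, where
\[
        g(z)=\frac{q_n(z)e^{-t'z}}{1+z}.
\]

Let $H_\omega$ be the completion of $H$ in the Hilbert norm defined by
\[
        \norm x_\omega^2=2\omega\int_0^\infty e^{-2\omega s}\norm{S(s)x}^2\dd s.
\]
Then $\norm x_\omega\leq L\norm x$. Since $\norm{S(\tau)x}\leq L\norm{S(s)x}$ for $s\leq\tau$, we also have $\norm{S(\tau)x}\leq2L\norm x_\omega$. Therefore
\begin{equation}\label{eq:renorming}
        \norm{S(\tau)g(A)}\leq2L^2\norm{g(A)}_{H_\omega\to H_\omega}.
\end{equation}
Every bounded operator commuting with the semigroup extends to $H_\omega$ without increase of norm. The semigroup itself extends to a $C_0$-semigroup with norm at most $e^{\omega s}$ at time $s$. Let $-A_\omega$ be its generator. The resolvent identity shows that the extension of $(i\xi I-A)^{-1}$ is the resolvent of $A_\omega$ at $i\xi$. Thus $r_{A_\omega}(i\xi)\geq r(\xi)$.

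Apply Theorem~\ref{thm:accretive} to $A_\omega+\omega I$ and to $g(z-\omega)$, which is the Laplace transform of an integrable function. We obtain
\begin{equation}\label{eq:g-bound}
 \norm{g(A)}_{H_\omega\to H_\omega}\leq C\sup\abs{g(x+i\xi)},
\end{equation}
where the supremum is over $\xi\in\R$ and $x\geq-\omega$, subject to $x\geq r(\xi)$ whenever $r(\xi)\geq2\omega$.

Take such a point, and put $u=1+\abs{\xi-2\pi n}$. We have $\abs{q_n(x+i\xi)}\leq C/u$ and $\abs{1+x+i\xi}^{-1}\leq C\delta e^{\ell(\xi)}$. Hence
\[
 \abs{g(x+i\xi)}\leq\frac{C\delta}u\,e^{\ell(\xi)-t'x}.
\]
Also $\abs{\ell(\xi)-\ell(2\pi n)}\leq\log u$. We claim that $\ell(\xi)-t'x\leq9+\log u$.

Suppose first that $r(\xi)\geq2\omega$, and put $\ell_+=\max\{\ell(\xi),0\}$. Then $x\geq\ell_+/t$ by \eqref{eq:ell}, and
\[
 \ell(\xi)-t'x\leq\ell_+\frac{1+\tau}t\leq(\Lambda+\log u)\frac{1+\tau}t\leq9+\log u.
\]
Suppose next that $r(\xi)<2\omega$. Then $\ell(\xi)\leq\Lambda/4$ and $-t'x\leq\Lambda/8$, so $\ell(\xi)-t'x\leq3\Lambda/8$. If $\Lambda=16$, this is at most $6$. Otherwise $\Lambda=\ell(2\pi n)$, and $\log u\geq\Lambda-\ell(\xi)\geq3\Lambda/4$. The claim follows in both cases.

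The supremum in \eqref{eq:g-bound} is therefore at most $C\delta$. Combining this with \eqref{eq:windows} and \eqref{eq:renorming} proves \eqref{eq:decay}.
\end{proof}

\end{document}
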